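\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

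\begin{document}

\title{The global sup-norm of $\GL(3)$ cusp forms and cancellation along horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an arithmetically normalized Hecke--Maa{\ss} cusp form for $\SL_3(\ZZ)$ with Laplace eigenvalue $\lambda_\phi$. We prove that
\[\|\phi\|_\infty\ll\lambda_\phi^{27/40-\delta},\qquad \delta=10^{-7},\]
on the whole non-compact space, with no assumption of temperedness or regularity. This improves the exponent $39/40$ of Blomer, Harcos and Maga, and lies well below Sarnak's exponent $3/4$ for compact subsets. The exponent $27/40$ is the analogue of the exponent $5/24$ of Iwaniec and Sarnak. We pass it by finding cancellation on the geometric side of the amplified pre-trace formula.
\end{abstract}

\maketitle

\section{Introduction}

How large can a joint eigenfunction $\phi$ of the invariant differential operators on a locally symmetric space be? Suppose that the space has dimension $d$ and rank $r$, and that $\phi$ has $L^2$-norm one and Laplace eigenvalue $\lambda_\phi$. Sarnak~\cite{Sa} showed that $\phi\ll\lambda_\phi^{(d-r)/4}$ on every fixed compact set. On arithmetic quotients one can do better for Hecke eigenfunctions. The prototype is the theorem of Iwaniec and Sarnak~\cite{IS}, who lowered the exponent for arithmetic surfaces from $1/4$ to $5/24$ by amplification. Cusps bring a second difficulty. A cusp form has large peaks in the cusp before it starts to decay, and Brumley and Templier~\cite{BT} proved that on $\GL(n)$ with $n$ large these peaks violate Sarnak's bound.

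This paper is about the space
\[X=\Gamma\bs G/K,\qquad \Gamma=\SL_3(\ZZ),\quad G=\SL_3(\RR),\quad K=\SO_3(\RR),\]
for which Sarnak's exponent is $3/4$. On compact sets, power savings in higher rank are due to Blomer--Pohl~\cite{BP}, Blomer--Maga~\cite{BM} and Marshall~\cite{Ma}. For compact subsets of $X$, Holowinsky, Nowland, Ricotta and Royer~\cite{HNRR} obtained the exponent $3/4-1/76+\eps$ for tempered forms with one bounded Langlands parameter. On all of $X$, Blomer, Harcos and Maga~\cite{BHM} proved
\begin{equation}\label{old}
\|\phi\|_\infty\ll_\eps\lambda_\phi^{39/40+\eps}
\end{equation}
for arithmetically normalized Hecke--Maa{\ss} cusp forms that are tempered at infinity. Felber and T\'oth~\cite{FT} record \eqref{old} as the best known global bound for $\GL(3)$. For general $\GL(n)$ see \cite{BHM2,FT}.

To describe the position of a point $z\in G$, let $\ell_1\leq\ell_2\leq\ell_3$ be the successive minima of the lattice $\Lambda_z:=z^{-1}\ZZ^3$, and put
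\[H(z):=\max(\ell_1^{-1},\ell_3)^3,\qquad Y(z):=\ell_3/\ell_1\leq H(z)^{2/3}.\]
These are functions on $X$. In the coordinates of \cite{BHM} on a Siegel set, $Y(z)\asymp y_1y_2$ and $H(z)\asymp y_1y_2\max(y_1,y_2)$. We call a Hecke--Maa{\ss} cusp form $\phi$ on $X$
\begin{itemize}
\item \emph{arithmetically normalized} if $\|\phi\|_2^2=L(1,\phi,\Ad)$;
\item \emph{$L^2$-normalized} if $\|\phi\|_2=1$.
\end{itemize}
For forms tempered at infinity, the first convention agrees up to an absolute constant with the normalization by the first Fourier coefficient used in \eqref{old}, see \cite[Section~1]{BHM}. Throughout the paper, $\delta:=10^{-7}$.

\begin{theorem}\label{thm1}
Every arithmetically normalized Hecke--Maa{\ss} cusp form $\phi$ on $X$ satisfies, for all $z\in G$ and $\eps>0$,
\[\phi(z)\ll_\eps\lambda_\phi^{3/4+\eps}H(z)^{-1/2}+\lambda_\phi^{5/8+\eps}.\]
\end{theorem}

\begin{theorem}\label{thm2}
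Every $L^2$-normalized Hecke--Maa{\ss} cusp form $\phi$ on $X$ satisfies
\[\phi(z)\ll\lambda_\phi^{27/40-\delta}\qquad\text{whenever}\qquad H(z)\leq\lambda_\phi^{3/20+3\delta}.\]
\end{theorem}

\begin{theorem}\label{thm3}
Every arithmetically normalized Hecke--Maa{\ss} cusp form $\phi$ on $X$ satisfies
\[\|\phi\|_\infty\ll\lambda_\phi^{27/40-\delta}.\]
\end{theorem}

\begin{remarks}
The spectral parameter of $\phi$ may be non-tempered or close to a wall. For $L^2$-normalized forms, Theorems~\ref{thm1} and \ref{thm3} acquire the factor $L(1,\phi,\Ad)^{-1/2}$, as \eqref{old} does. We are not able to remove it in general. For self-dual $\phi$ it is $O_\eps(\lambda_\phi^\eps)$ by \cite[Cor.~C]{RW}, and \eqref{final} below shows that Theorem~\ref{thm3} then holds in both normalizations. Our exponent is presumably far from optimal: the lower bound of \cite{BT} for self-dual forms has exponent $3/8$. We have not optimized $\delta$.
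\end{remarks}

The proof of Theorem~\ref{thm1} needs no pointwise bounds for Whittaker functions. The Rankin--Selberg integral shows that little of the mass of $\phi$ lies high in the cusp, and the pre-trace inequality at $z$ only involves the mass near $z$.

For Theorem~\ref{thm2} we amplify as in \cite{IS}, using primes of size $L$ and the Hecke relation employed in \cite{HRR,HNRR}. Let $T\asymp\lambda_\phi^{1/2}$. The diagonal contributes about $T^3/L$ to $|\phi(z)|^2$. The matrices in general position, estimated in absolute value, contribute about $T^{3/2}L^4$. These terms balance at $L=T^{3/10}$, which explains the exponent $27/40$. Lemma~\ref{count} shows that the remaining matrices do no harm, uniformly up to the height where Theorem~\ref{thm1} takes over. To go further, we observe that almost all Hecke neighbours of $z$ of type $(q^{-1},1,q)$ sit at rational points $a/q$ on a family of closed horocycles that does not depend on $q$. Varying $q$ then produces exponential sums with nearly monomial phases, and these give the saving in Lemma~\ref{neighbours}.

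We always assume that $\lambda_\phi$ is large, which excludes only finitely many forms. The number $\eps>0$ is arbitrarily small, may change from line to line, and may enter the implied constants.

\section{Archimedean parameters and the test function}

Let $\af\subset\RR^3$ be the plane of vectors with coordinate sum zero. If $g\in G$ has singular values $e^{c_1}\geq e^{c_2}\geq e^{c_3}$, we write
\[C(g):=(c_1,c_2,c_3)\in\af,\qquad r(g):=c_1-c_3,\qquad r_0(g):=\min(c_1-c_2,c_2-c_3).\]
Multiplying $g$ by $h$ changes $r(g)$ and $r_0(g)$ by at most $r(h)=r(h^{-1})$. Haar measure has density $\prod_{i<j}\sinh(c_i-c_j)$ in Cartan coordinates, so for $0<\sigma\leq\rho\ll1$ the set
\[\Omega(\rho,\sigma):=\{g\in G:\ r(g)\leq\rho,\ r_0(g)\leq\sigma\}\]
has volume $O(\sigma^2\rho^3)$. The spherical function with parameter $\nu\in\af_\CC$ is
\begin{equation}\label{sph}
\varphi_\nu(g)=\int_K|gke_1|^{\nu_1-\nu_2-1}\,|g^{-\top}ke_3|^{\nu_2-\nu_3-1}\,dk.
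\end{equation}
We quote two estimates, both for $g$ in a fixed compact set. The first is due to Xiaocheng Li~\cite[Thm.~1.1]{Li1} and the second to Blomer and Pohl~\cite[Thm.~2]{BP}:
\begin{align}
\varphi_{i\nu}(g)&\ll\sum_{\pi\in S_3}\prod_{j<l}\bigl(1+|\nu_{\pi j}-\nu_{\pi l}|\,|c_j-c_l|\bigr)^{-1/2},&&\nu\in\af,\label{Li}\\
\varphi_\nu(g)&\ll\bigl(1+|\nu|r(g)\bigr)^{-1/2},&&\nu\in\af_\CC,\ \Re\nu\ll1.\label{BP}
\end{align}

Let $\mu\in\af_\CC$ be the Langlands parameter of $\phi$. Thus $|\Re\mu_j|<1/2$ by \cite{JS}, and every bi-$K$-invariant $\kappa\in C_c^\infty(G)$ satisfies
\begin{equation}\label{eigen}
\int_G\phi(zh)\kappa(h)\,dh=\hat\kappa(\mu)\phi(z),\qquad\text{where}\qquad\hat\kappa(\nu):=\int_G\kappa\,\varphi_\nu.
\end{equation}
We put
\[\tau:=\Im\mu,\qquad T:=2+|\tau|\asymp\lambda_\phi^{1/2},\qquad U:=1+\min_{j<l}|\tau_j-\tau_l|\ll T,\]
and we introduce the majorant
\[\omega(g):=1_{r(g)\leq1}\,\bigl(1+Tr(g)\bigr)^{-1}\bigl(1+Tr_0(g)\bigr)^{-1/2}.\]

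\begin{lemma}\label{test}
There is a smooth bi-$K$-invariant function $\kappa$, supported in $r\leq1/2$, such that $|\hat\kappa(\mu)|\geq1$ and $\Psi(g):=\int_G\kappa(h)\ov{\kappa(gh)}\,dh$ satisfies
\begin{gather}
\Psi(g)=\int_\af\varphi_{i\nu}(g)W(\nu)\,d\nu\quad\text{with}\quad 0\leq W(\nu)\ll_AT^2U(1+|\nu-\tau|)^{-A}\quad\text{for all }A>0,\label{inv}\\
\Psi(g)\ll(U/T)^{1/2}\,T^3\omega(g).\label{Psi}
\end{gather}
\end{lemma}

\begin{proof}
Fix an $S_3$-invariant function $0\leq\psi\in C_c^\infty(\af)$ of integral one, with nonnegative Fourier transform and with support close to the origin. Write $e_\nu(x):=\sum_{\pi\in S_3}e^{\langle\pi\nu,x\rangle}$. By the Paley--Wiener theorem~\cite{Ga}, there is a function $\kappa$ with the required support such that $\hat\kappa(\nu)=\int_\af\psi\,e_\nu\ov{e_{i\tau}}$. We have $\hat\kappa(i\tau)\geq6$, and $|\hat\kappa(\mu)-\hat\kappa(i\tau)|\leq1$ if the support of $\psi$ is small enough.

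By spherical inversion, $\Psi$ is the integral of $|\hat\kappa(i\nu)|^2\varphi_{i\nu}$ over a closed Weyl chamber containing $\tau$, against a density that is $O\bigl(\prod_{j<l}(1+|\nu_j-\nu_l|)\bigr)$. This gives \eqref{inv}. The numbers $1+|\tau_j-\tau_l|$ have sizes $U,T,T$, and the numbers $|c_j-c_l|$ have sizes $r_0,r,r$. Hence, up to a factor $O((1+|\nu-\tau|)^3)$, each product $\prod(1+|\nu_{\pi j}-\nu_{\pi l}||c_j-c_l|)$ is at least
\[(1+Ur_0)(1+Tr)^2\qquad\text{or}\qquad(1+Tr_0)(1+Tr)(1+Ur).\]
Both are $\gg(U/T)(1+Tr_0)(1+Tr)^2$, so \eqref{Psi} follows from \eqref{Li} and \eqref{inv}.
\end{proof}

\section{Lattices in the cusp}

Fix $z\in G$, and abbreviate $\Lambda_z,H(z),Y(z)$ to $\Lambda,H,Y$. The dual lattice $\Lambda^*$ has successive minima of sizes $\ell_3^{-1},\ell_2^{-1},\ell_1^{-1}$. The nonzero vectors of $\Lambda$ and $\Lambda^*$ have length at least $H^{-1/3}$, and
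\begin{equation}\label{ball}
\#\{v\in\Lambda\cup\Lambda^*:\ 0<|v|\leq R\}\ll H^{1/3}(R+R^2)+R^3.
\end{equation}
For primitive $v\in\Lambda^*$, the lattice $\Lambda\cap v^\perp$ has covolume $|v|$, and the same holds with $\Lambda$ and $\Lambda^*$ exchanged. In particular, all their rank two sublattices have covolume at least $H^{-1/3}$. We also recall that if the lattice points of a symmetric convex body span the ambient space, then their number is at most a constant times the volume divided by the covolume.

\begin{lemma}\label{cusp}
Let $0<\rho\ll1$.
\begin{itemize}
\item[(a)] Any ball of radius $\rho$ in $\mathrm{M}_3(\RR)$ contains $O((1+\rho Y)^2)$ elements of $\End(\Lambda)=z^{-1}\mathrm{M}_3(\ZZ)z$.
\item[(b)] There are $O((1+\rho Y)^2)$ elements $\gamma\in\Gamma$ with $r(z^{-1}\gamma z)\leq\rho$.
\item[(c)] We have $\sum_{\gamma\in\Gamma}\omega(z^{-1}\gamma z)\ll T^\eps\bigl(1+HT^{-1}+Y^2T^{-3/2}\bigr)$.
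\end{itemize}
\end{lemma}

\begin{proof}
We may take $z=n\diag(a_1,a_2,a_3)$ in a Siegel set, with $n$ upper-triangular unipotent and $a_i\asymp\ell_i^{-1}$. Let $y_-\leq y_+$ be the numbers $a_1/a_2$ and $a_2/a_3$ in increasing order. Then $y_-\gg1$, $Y\asymp y_-y_+$ and $H\asymp y_+Y$.

(a) The $(i,j)$ entry of $z^{-1}Mz$ is $(a_j/a_i)(M_{ij}+\cdots)$, where the dots involve only the other entries $M_{i'j'}$ with $i'\geq i$ and $j'\leq j$. Choosing the entries of $M$ from the bottom left corner onwards, we get $O((1+\rho y_-)(1+\rho y_+)(1+\rho Y))$ possibilities. This is $O((1+\rho Y)^2)$.

(b) The vectors $z^{-1}\gamma e_1\in\Lambda$ and $z^\top\gamma^{-\top}e_3\in\Lambda^*$ have lengths $O(\ell_1)$ and $O(\ell_3^{-1})$, so there are $O(1)$ choices for them. If they agree for $\gamma$ and $\gamma_0$, then $u:=z^{-1}\gamma_0^{-1}\gamma z$ is upper-triangular unipotent with $r(u)\leq2\rho$. This forces $u=1+O(\rho)$, see \cite[Lemma~3]{BHM}, and (a) applies.

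(c) By dyadic decomposition it suffices to bound
\begin{equation}\label{dyadic}
(T\rho)^{-1}(T\sigma)^{-1/2}\,\#\{\gamma:\ z^{-1}\gamma z\in\Omega(\rho,\sigma)\},\qquad T^{-1}\leq\sigma\leq\rho\leq1.
\end{equation}
If $y_-\ll1$, then $Y^2\ll H$, and (b) gives $O(1+H/T)$. If $y_-$ exceeds a large constant, the two vectors in (b) are shortest vectors of their lattices. Then $g=z^{-1}\gamma z$ is upper-triangular, with diagonal entries $\pm1$ and other entries $O(\rho)$. Its upper left $2\times2$ block has singular values $e^{\pm\alpha}$, where $2\sinh\alpha=|g_{12}|$. Interlacing gives $c_1\geq\alpha\geq c_2\geq-\alpha\geq c_3$, whence $|c_2|\leq\alpha\leq|c_2|+\sigma$. The same holds for the lower right block, so $|g_{12}|=|g_{23}|+O(\sigma)$. Counting entries as in (a), we find that \eqref{dyadic} is
\[\ll\frac{(1+\rho y_-)(1+\rho Y)}{T\rho}\cdot\frac{1+\sigma y_+}{(T\sigma)^{1/2}}\ll\Bigl(1+\frac{y_-Y}{T}\Bigr)\Bigl(1+\frac{y_+}{T^{1/2}}\Bigr)\ll1+\frac HT+\frac{Y^2}{T^{3/2}}.\qedhere\]
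\end{proof}

For a compactly supported function $f$ on $G/K$, define $f_z(w):=\sum_{\gamma\in\Gamma}f(z^{-1}\gamma w)$, a function on $X$. Unfolding gives $\langle F,f_z\rangle=\int_GF(zh)\ov{f(h)}\,dh$. By Lemma~\ref{cusp}(b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{period}
\|f_z\|_{L^2(X)}\ll(1+\rho Y(z))\,\|f\|_{L^2(G)}\qquad\text{if $f$ is supported in $r\leq\rho\ll1$}.
\end{equation}

\section{Hecke operators and the spectral decomposition}

Let $L$ be large, and let $\Pc$ be the set of primes in $[L,2L]$. For positive integers $m,n$ we put
\[\Mc(m,n):=(m^2n)^{-1/3}\,\Gamma\diag(1,m,mn)\Gamma\subset G,\qquad\Tc_{m,n}F(z):=\sum_{\gamma\in\Gamma\bs\Mc(m,n)}F(\gamma z).\]
These operators commute, they are multiplicative in $(m,n)$, and $\Tc_{m,n}^*=\Tc_{n,m}$. Let $A_p:=p^{-1}\Tc_{1,p}$ and $B_p:=p^{-2}\Tc_{p,p}$. Macdonald's formula \cite[Section~V.3]{Mac} (see also \cite{HRR}) gives
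\begin{equation}\label{hecke}
B_p=A_pA_p^*-(1+p^{-1}+p^{-2}),\qquad p^{-4}\Tc_{p^2,p^2}=(A_pA_p^*)^2+Q_p(A_p,A_p^*),
\end{equation}
where $Q_p$ is a polynomial of degree at most three with absolutely bounded coefficients.

Langlands' spectral decomposition \cite[Section~10.13]{Go} splits $L^2(X)$ into three Hecke invariant parts. The first consists of the constants. The second, which we call \emph{degenerate}, is spanned by the series
\[E(z,s):=\frac12\sum_{v\in\Lambda_z\text{ primitive}}|v|^{-3s},\qquad s=\tfrac12+it,\]
and its spectral measure is a constant multiple of $dt$. The third, which we call \emph{generic}, is spanned by the cusp forms, the minimal Eisenstein series, and the Eisenstein series induced from cusp forms for $\SL_2(\ZZ)$.

Let $a_p$ and $\lambda$ be the eigenvalues of $A_p$ and of the Laplacian $\Delta$ at a point of the spectrum. Then $a_p\ll p$ on the constants, and $a_p\ll p^{1/2}$ elsewhere \cite{JS}. By Xiannan Li~\cite[Thm.~2]{Li2}, a cusp form $\varpi$ of level one on $\GL(2)$ or $\GL(3)$ satisfies
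\begin{equation}\label{RSbound}
L(1+\eps,\varpi\times\tilde\varpi)\ll\lambda_\varpi^\eps.
\end{equation}
Consequently
\begin{equation}\label{average}
\sum_{p\in\Pc}|a_p|^2\ll L^{1+\eps}(1+\lambda)^\eps\qquad\text{on the generic spectrum}.
\end{equation}

We also need the bound
\begin{equation}\label{epstein}
E(z,\tfrac12+it)\ll H(z)^{1/2}+|t|^{3/4}.
\end{equation}
To prove it, recall that $2\zeta(3s)E(z,s)$ is the Epstein zeta function of $\Lambda_z$. After multiplication by $\pi^{-3s/2}\Gamma(3s/2)$, it is invariant under $(s,\Lambda_z)\mapsto(1-s,\Lambda_z^*)$, and its only poles are at $s=0,1$, with residues independent of $z$. The approximate functional equation (as in \cite[Section~5.2]{IK}, with the weight $e^{u^2}$) therefore bounds it on the critical line by
\[\ll1+\sum_{0\neq v\in\Lambda_z\cup\Lambda_z^*}|v|^{-3/2}\Bigl(1+\frac{|v|^2}{1+|t|}\Bigr)^{-2}.\]
Now \eqref{epstein} follows from \eqref{ball}.

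We use these facts for counting, in the spirit of the equidistribution of Hecke points \cite{COU}. Given $0<\sigma\leq2$, let $\beta\geq0$ be a smooth bi-$K$-invariant function of integral one, supported in $r\leq\sigma$, with $\Delta^j\beta\ll_j\sigma^{-5-2j}$. For a bounded right $K$-invariant set $\Omega\subset G$, let $\Omega^\sigma:=\{gh:g\in\Omega,\ r(h)\leq\sigma\}$. By unfolding,
\begin{equation}\label{smooth}
\#\{\gamma\in\Mc(m,n):\ w^{-1}\gamma z\in\Omega\}\leq\bigl\langle\Tc_{m,n}(1_{\Omega^\sigma})_w,\beta_z\bigr\rangle.
\end{equation}

\begin{lemma}\label{equi}
Let $p\in\Pc$, $j\in\{1,2\}$ and $z,w\in G$. If $\Omega$ lies in a fixed compact set, then
\[\#\{\gamma\in\Mc(p^j,p^j):\ w^{-1}\gamma z\in\Omega\}\ll L^{4j}\vol(\Omega^\sigma)+L^{3j}\sigma^{-5/2}Y(z)Y(w).\]
If $H(z)\leq L$, then also $(\Tc_{p,p}Y)(z)\ll L^4$.
\end{lemma}

\begin{proof}
By \eqref{hecke}, the norm of $\Tc_{p^j,p^j}$ is $O(L^{4j})$ on the constants and $O(L^{3j})$ on their orthogonal complement. So the first claim follows from \eqref{smooth} and \eqref{period}. For $\gamma\in\Mc(p,p)$ we have $Y(\gamma z)\leq p^2Y(z)$, so in the second claim we can replace $Y$ by $Y_0:=\min(Y,4L^3)$. The measure on a Siegel set is $dx\,dy_1dy_2/(y_1y_2)^3$, whence $\|Y_0\|_1\ll1$ and $\|Y_0\|_2\ll\log L$. With $\sigma=1$ we obtain $(\Tc_{p,p}Y_0)(z)\ll\langle\Tc_{p,p}Y_0,\beta_z\rangle\ll L^4+L^3Y(z)\log L\ll L^4$.
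\end{proof}

\section{An upper bound for the number of Hecke returns}

The amplifier will produce the sets
\[\Mc_1:=\bigcup_{p,q\in\Pc}\Mc(p,q),\qquad\Mc_2:=\bigcup_{p,q\in\Pc}\Mc(pq,pq),\]
where $p=q$ is allowed. Let $M_j(\rho,\sigma)$ be the number of $\gamma\in\Mc_j$ with $z^{-1}\gamma z\in\Omega(\rho,\sigma)$.

\begin{lemma}\label{count}
If $H(z)\leq L$ and $0<\sigma\leq\rho\leq2$, then
\[M_1(\rho,\rho)\ll L^{3+\eps}(1+L^{13/4}\rho),\qquad M_2(\rho,\sigma)\ll L^{5+\eps}(1+L^{13/4}\rho)+L^{10+\eps}\sigma^2\rho^3.\]
\end{lemma}

The proof occupies this section. Note that $Y=Y(z)\leq L^{2/3}$.

\subsection{The range $\rho\geq L^{-9/4}$}
First let $L^{-1}\leq\sigma\leq\rho$. We sum \eqref{smooth} over $p,q$, with $w=z$ and $\Omega=\Omega(\rho,\sigma)$, so that $\Omega^\sigma\subset\Omega(2\rho,2\sigma)$. By \eqref{hecke}, the Hecke operator belonging to $\Mc_j$ has eigenvalues
\[\ll L^{2j}\Bigl(\sum_{p\in\Pc}(1+|a_p|^j)\Bigr)^2.\]
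Thus the constants contribute $O(L^{2+4j}\sigma^2\rho^3)$. On the degenerate spectrum the eigenvalues are $O(L^{2+3j})$. There the spherical transform of $1_{\Omega^\sigma}$ is $O(\sigma^2\rho^3(\rho|t|)^{-1/2})$ by \eqref{BP}, and that of $\beta$ is $O((1+\sigma|t|)^{-4})$. By \eqref{epstein}, this part contributes
\[\ll L^{2+3j}\sigma^2\rho^3\int_\RR\frac{(L+|t|^{3/2})\,dt}{(\rho|t|)^{1/2}(1+\sigma|t|)^4}\ll L^{2+3j}\rho^{5/2}(1+L\sigma^{3/2}).\]
On the generic spectrum we use \eqref{average} and the Cauchy--Schwarz inequality. By \eqref{period} and interpolation between $\beta$ and $\Delta\beta$,
\[\|(1_{\Omega^\sigma})_z\|_2\ll\sigma\rho^{3/2}(1+\rho Y),\qquad\|(1+\Delta)^\eps\beta_z\|_2\ll\sigma^{-5/2-2\eps}(1+\sigma Y).\]
Altogether,
\begin{equation}\label{spectral}
L^{-\eps}M_j(\rho,\sigma)\ll L^{2+4j}\sigma^2\rho^3+L^{2+3j}\rho^{5/2}(1+L\sigma^{3/2})+L^{2+2j}\Bigl(\frac\rho\sigma\Bigr)^{3/2}(1+\rho L^{2/3})(1+\sigma L^{2/3}).
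\end{equation}
For $j=1$ and $\sigma=\rho$, the right hand side is $O(L^6\rho^2)$. For $j=2$ it is $O(L^{10}\sigma^2\rho^3+L^{49/6}\rho^{3/2})$. Both bounds are admissible.

If $\sigma<L^{-1}\leq\rho$, we enlarge $\sigma$ to $L^{-1}$ and obtain $M_2(\rho,\sigma)\ll L^{49/6+\eps}\rho$. If $L^{-9/4}\leq\rho<L^{-1}$, we enlarge both parameters to $L^{-1}$, and \eqref{spectral} gives $M_j(\rho,\sigma)\ll L^{2+2j+\eps}\leq L^{1+2j+\eps}L^{13/4}\rho$. These bounds are admissible too.

\subsection{The contribution of $\Mc_2$ for $\rho<L^{-9/4}$}
Fix $m=pq$. It suffices to show that there are $O(L^3(1+L^{13/4}\rho))$ matrices $g\in z^{-1}\Mc(m,m)z$ with $r(g)\leq\rho$. Such a matrix satisfies $mg^{\pm1}\in\End(\Lambda)$ and $g^{-1}=g^\top+O(\rho)$. The number
\[\det(g-1)=\tr g-\tr g^{-1}\]
lies in $m^{-1}\ZZ$ and is $O(\rho)$, so it vanishes. Therefore
\[J:=m\adj(g-1)=m(g+g^{-1}+1-\tr g)\in\End(\Lambda)\]
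has rank at most one. Moreover, $J\ll L^2$ and $J-J^\top\ll\rho L^2$.

We first count the possible $J\neq0$. Write $J=nuv^\top$ with an integer $n\geq1$ and primitive vectors $u\in\Lambda$, $v\in\Lambda^*$. By symmetry we may assume $|u|\leq|v|$, so that $n|u|^2\ll L^2$. Given $n$ and $u$, the vector $v$ lies in a cylinder around $\RR u$, centred at the origin, of length $O(R)$ and radius $O(\rho R)$, where $R:=L^2/(n|u|)$. According as the points of $\Lambda^*$ in this cylinder span a space of dimension one, two or three, the number of primitive ones is $O(1)$, $O(\rho R^2L^{1/3})$ or $O(\rho^2R^3)$. By \eqref{ball},
\[\sum_{0<|u|\ll L}|u|^{-2}\ll L,\qquad\sum_{0<|u|\ll L}|u|^{-3}\ll L^{4/3}.\]
Summing over $n$ and $u$, we find that the number of $J$, including $J=0$, is
\[\ll L^3+\rho L^{16/3}+\rho^2L^{22/3}\ll L^3(1+\rho L^{7/3}).\]

Next we show that $J$ confines $g$ to two balls of radius $O(\rho)$. As $\tr J=m(3-\tr g)$, the matrix $J$ determines $g+g^{-1}$, and hence the square of $D:=g-g^{-1}$. Let $g-g^\top$ be the cross product with $x\in\RR^3$. Since $D=g-g^\top+O(\rho)$,
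\[\tr D^2=-2|x|^2+O(\rho|x|+\rho^2).\]
This determines $|x|$ up to $O(\rho)$. If $J=0$, then $D^2=0$ and $x\ll\rho$. If $J\neq0$, then $(g-1)J=0$ gives $Du=0$, so $x$ lies within $O(\rho)$ of $\RR u$. In both cases $x$ is determined up to sign and an error $O(\rho)$, as claimed.

By Lemma~\ref{cusp}(a), applied to $mg$, the number of matrices $g$ is therefore
\[\ll L^3(1+\rho L^{7/3})(1+\rho L^{8/3})^2\ll L^3(1+L^{13/4}\rho).\]

\subsection{The contribution of $\Mc_1$ for $\rho<L^{-9/4}$}
Fix a shortest vector $e$ of $\Lambda$. To $g\in z^{-1}\Mc(p,q)z$ with $r(g)\leq\rho$ we attach the triple $(a,p,q)$, where
\[a:=dge\in\Lambda,\qquad d:=(p^2q)^{1/3},\qquad|a|=d\ell_1(1+O(\rho)).\]
If $g_0$ and $g$ have the same triple, then $h:=g_0^{-1}g$ fixes $e$, and it lies within $O(\rho)$ of a rotation about $e$.

Suppose that $a\in p\Lambda$. There are $O(1)$ choices for $a/p$, and each determines $q/p$ up to $O(\rho)$. So there are $O(L)$ such triples. For each of them, $dg$ lies within $O(\rho L)$ of a curve of length $O(L)$, hence in $O(L^{5/3})$ balls of radius $L^{-2/3}$. By Lemma~\ref{cusp}(a), this case gives $O(L^{8/3})$ matrices in total.

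Suppose that $a\notin p\Lambda$. There are $O(L^3)$ choices for $a$, and then $O(1+\rho L^3)$ choices for the integer $p^2q$. It remains to see that each triple arises from $O(1)$ matrices. As $dg$ has rank one modulo $p$, both $dg\Lambda$ and $dg_0\Lambda$ are sublattices of index $q$ in $\ZZ a+p\Lambda$. Hence $qh\in\End(\Lambda)$.

Let $\bar h$ be the map induced by $h$ on the plane $\RR^3/\RR e$. It has determinant one and lies within $O(\rho)$ of a rotation. If $|\tr\bar h|\geq2$, this implies $\bar h=\pm1+O(\rho)$. For the elliptic $\bar h$ we use a familiar commutation argument (cf.\ \cite{BL}). The commutator of two elements $q\bar h$ is an endomorphism of $\Lambda/\ZZ e$ of norm $O(\rho L^2)=o(1)$, so its determinant is zero. But a commutator with an elliptic element is antilinear for the complex structure defined by that element, so it is invertible or zero. Thus the elliptic $q\bar h$ commute. They are then integers of norm $q^2$ in a single imaginary quadratic field, and there are $O(1)$ of these.

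It follows that $qh$ lies in $O(1)$ balls of radius $O(\rho L)$. Since $\rho LY\ll1$, Lemma~\ref{cusp}(a) leaves $O(1)$ possibilities. This completes the proof of Lemma~\ref{count}.

\section{Cancellation along horocycles}

From now on we fix
\begin{equation}\label{param}
\theta:=8\delta,\qquad\eta:=10\theta,\qquad L:=T^{3/10+\theta},\qquad\text{so that}\qquad L^{13/4}\leq T\leq L^{10/3}.
\end{equation}
In this section $z$ is a point with $H(z)\leq L/8$.

\subsection{Decomposing the test function}
By a \emph{wave} we mean a function $f(g)=b(C(g))e^{i\Phi(C(g))}$, where $b$ and $\Phi$ are smooth real functions with the following properties.
\begin{itemize}
\item The function $b$ is supported where $r\leq2$ and $r_0\geq T^{-\eta}$, and it satisfies $b\ll1$ and $\nabla b\ll T^\eta$.
\item On bounded subsets of $\af$, the derivatives of $\Phi$ of any fixed order are $O(T)$, and $\nabla\Phi=\nu+O(T^{2/3})$ for some constant $\nu\in\af$ with $|\nu|\asymp T$.
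\end{itemize}
Let $0\leq\chi\leq1$ be a smooth function of $C(g)$ which has the first property and equals $1$ where $r\leq1$ and $r_0\geq2T^{-\eta}$. The next lemma is a crude but uniform version of the stationary phase analysis of Duistermaat, Kolk and Varadarajan~\cite{DKV}.

\begin{lemma}\label{waves}
If $U\geq T^{1-\eta}$, then $\chi\Psi$ is, up to an error $O(T^{-10}\chi)$, an integral of waves with respect to a measure of total mass $O(T^{3/2+9\eta})$.
\end{lemma}

\begin{proof}
In \eqref{inv} we may restrict to $|\nu-\tau|\leq T^\eta$. Then $|\nu|\asymp T$ and $|\nu_j-\nu_l|\gg T^{1-\eta}$ for $j\neq l$. Let $a:=\diag(e^{c_1},e^{c_2},e^{c_3})$ lie in the support of $\chi$. The phase of the integral \eqref{sph} for $\varphi_{i\nu}(a)$ is
\[\Phi(C,k)=(\nu_1-\nu_2)\log|ake_1|+(\nu_2-\nu_3)\log|a^{-1}ke_3|.\]
Write $k^\top a^2k=n^\top a'n$, with $a'$ diagonal and $n$ upper-triangular unipotent. The derivatives of $\Phi$ under right multiplication of $k$ by the three coordinate rotations are
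\[(\nu_1-\nu_2)n_{12},\qquad(\nu_2-\nu_3)n_{23},\qquad(\nu_1-\nu_3)n_{13}-(\nu_2-\nu_3)n_{12}n_{23}.\]
Hence $|\nabla_k\Phi|\gg T^{1-\eta}\|n-1\|$. On the other hand, $a^2k=ka'+O(\|n-1\|)$, and the diagonal entries of $a^2$ are $\gg T^{-\eta}$ apart. So $k$ lies within $O(T^\eta\|n-1\|)$ of a signed permutation matrix.

We cut off the integral smoothly at distance $T^{-1/2+3\eta}$ from these matrices. On the remaining set $|\nabla_k\Phi|\gg T^{1/2+\eta}$, the higher derivatives of $\Phi$ are $O(T)$, and the $j$-th derivatives of the cutoff are $O(T^{j/2})$. Each integration by parts saves $T^\eta$, so this part is negligible.

The other $k$ form a set of measure $O(T^{-3/2+9\eta})$. At a signed permutation matrix, $\nabla_C\Phi$ is a permutation of $\nu$. So for each of these $k$, the integrand multiplied by $\chi$ is a wave. Finally, $\int_\af W\ll T^3$.
\end{proof}

\subsection{A mean square along one horocycle}
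Fix a wave $f$ and a prime $p\in\Pc$, and define a function on $X$ by
\[F(w):=\sum_{\gamma\in\Mc(p,p)}f(z^{-1}\gamma w).\]
The set $\Mc(p,p)$ is stable under inversion, so Lemma~\ref{equi} gives
\begin{equation}\label{trivial}
F(w)\ll L^4+L^{11/3}Y(w).
\end{equation}
We shall improve this on average by means of Heath-Brown's derivative test~\cite[Thm.~1]{HB}. It states that if $j\geq3$ and $\vartheta$ is a smooth real function with $|\vartheta^{(j)}|\asymp\lambda_j$ on an interval $I$ of length at most $N$, then
\[\sum_{t\in I\cap\ZZ}e^{i\vartheta(t)}\ll_jN^{1+\eps}\Bigl(\lambda_j^{\frac1{j(j-1)}}+N^{-\frac1{j(j-1)}}+N^{-\frac2{j(j-1)}}\lambda_j^{-\frac2{j^2(j-1)}}\Bigr).\]
In particular,
\begin{equation}\label{HB}
\sum_{t\in I\cap\ZZ}e^{i\vartheta(t)}\ll_jN^{1-\frac1{j(j-1)}+\eps}\qquad\text{if $j\geq4$ and $N^{-2}\leq\lambda_j\leq N^{-1}$}.
\end{equation}

\begin{lemma}\label{horo}
Let $u,v\in\RR^3$ be orthogonal unit vectors, and put $n(x):=1+xuv^\top$. Suppose that $w_0\in G$ and $N,\alpha,t_0\in\RR$ satisfy
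\[Y(w_0)\ll L^{1/6},\qquad L^{1/5}\leq N\leq L^{21/100},\qquad L^{-2}\ll|\alpha|\ll L^{-1/20}.\]
Then
\[\sum_{\substack{t\in t_0+\ZZ\\N\leq t\leq2N}}\bigl|F\bigl(w_0n(\alpha N/t)\bigr)\bigr|^2\ll NL^{8-1/1600}.\]
\end{lemma}

\begin{proof}
Only the matrices $g\in z^{-1}\Mc(p,p)w_0$ with $r(g)\leq3$ and $r_0(g)\geq T^{-\eta}/2$ contribute. By Lemma~\ref{equi} there are $O(L^4)$ of them. Opening the square, we obtain a sum over pairs $(g,g')$ of
\[S(g,g'):=\sum_tf\bigl(gn(\alpha N/t)\bigr)\ov{f\bigl(g'n(\alpha N/t)\bigr)}.\]

The eigenvalues of $n(x)^\top g^\top gn(x)$ remain simple for complex $x$ in a disc of radius $\gg T^{-\eta}$ about the origin. By Cauchy's estimate, the $j$-th derivative of $x\mapsto C(gn(x))$ is $O_j(T^{j\eta})$ for $|x|\leq|\alpha|$. Let $k_1,k_2,k_3$ be unit eigenvectors of $g^\top g$ for the eigenvalues $e^{2c_1},e^{2c_2},e^{2c_3}$. First order perturbation shows that $c_i(gn(x))$ has derivative $\langle k_i,u\rangle\langle k_i,v\rangle$ at $x=0$. With $\nu$ as in the definition of a wave, put
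\[\xi(g):=\sum_{i=1}^3\nu_i\langle k_i,u\rangle\langle k_i,v\rangle.\]
Then $P(x):=\Phi(C(gn(x)))-\Phi(C(g'n(x)))$ satisfies, for $|x|\leq|\alpha|$,
\begin{equation}\label{deriv}
P'(x)=\xi(g)-\xi(g')+O(T^{2/3}+T^{1+2\eta}|\alpha|),\qquad P^{(j)}(x)\ll_jT^{1+j\eta}.
\end{equation}

\emph{Pairs with $|\xi(g)-\xi(g')|>TL^{-1/100}$.} Let $\vartheta(t):=P(\alpha N/t)$ and $x=\alpha N/t$. By the chain rule and \eqref{deriv}, for each fixed $j\geq1$,
\[\vartheta^{(j)}(t)=(-1)^jj!\,t^{-j}x\,\bigl(\xi(g)-\xi(g')+O(TL^{-1/25})\bigr).\]
Thus $|\vartheta^{(j)}|\asymp\Theta N^{-j}$ on $[N,2N]$, where $\Theta:=|\alpha|\,|\xi(g)-\xi(g')|$. By \eqref{param} we have $N^5\leq\Theta\leq N^{17}$, so $N^{-2}\leq\Theta N^{-j}\leq N^{-1}$ for some $6\leq j\leq18$. The amplitude in $S(g,g')$ is bounded and has total variation $O(T^\eta|\alpha|)=O(1)$. Partial summation and \eqref{HB} give
\[S(g,g')\ll N^{1-1/306+\eps}\ll NL^{-1/1600}.\]

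\emph{The remaining pairs.} We claim that each $g'$ occurs in $O(L^{4-1/200})$ of them, so that the trivial bound $S(g,g')\ll N$ suffices. Choose the signs so that $k:=(k_1,k_2,k_3)\in K$. Then $\xi=\tr(\diag(\nu)k^\top Vk)$, where $V:=(uv^\top+vu^\top)/2$ has the distinct eigenvalues $V_i\in\{0,\pm1/2\}$. At a critical point of this function on $K$, the matrices $\diag(\nu)$ and $k^\top Vk$ commute. In a common eigenbasis, the second derivatives along the coordinate rotations are $-2(\nu_i-\nu_j)(V_i-V_j)$, and they are not all zero. By compactness, at every point of $K$ some first or second derivative of $\xi/T$ is $\gg1$. Hence $\xi/T$ lies in a given interval of length $\ell$ only on a subset of $K$ of measure $O(\ell^{1/2})$.

Let $\Omega$ be the set of inverses of all $g\in G$ with $r(g)\leq3$, $r_0(g)\geq T^{-\eta}/2$ and $|\xi(g)-\xi(g')|\leq TL^{-1/100}$. It is right $K$-invariant. Take $\sigma:=L^{-1/50}$. Passing from $\Omega$ to $\Omega^\sigma$ changes $g^\top g$ by $O(\sigma)$, hence $k$ by $O(\sigma T^\eta)$ and $\xi$ by $O(TL^{-1/100})$. In Cartan coordinates we obtain $\vol(\Omega^\sigma)\ll L^{-1/200}$. Lemma~\ref{equi} now bounds the number of $g$ by $O(L^{4-1/200}+L^{3+1/20+2/3+1/6})$, which proves the claim.
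\end{proof}

\subsection{Placing the Hecke neighbours on horocycles}
Let $\Nc$ be the disjoint union over $q\in\Pc$ of the finite sets $\Gamma\bs\Mc(q,q)z$. It has $O(L^5)$ elements.

\begin{lemma}\label{neighbours}
We have $\sum_{w\in\Nc}|F(w)|\ll L^{9-1/3200}$.
\end{lemma}

\begin{proof}
If $Y(w)>L^{1/6}$, then $F(w)\ll L^{4-1/6}Y(w)$ by \eqref{trivial}. Since $\sum_{w\in\Nc}Y(w)\ll L^5$ by Lemma~\ref{equi}, these points contribute $O(L^{9-1/6})$, and we remove them. At all other points $F(w)\ll L^4$, so we are free to discard $O(L^{5-1/100})$ more.

\emph{Step 1: transvections.} A point $w\in\Gamma\bs\Mc(q,q)z$ is determined by its lattice $\Lambda_w$. The intersection of $\Lambda_w$ with $\Lambda=\Lambda_z$ has index $q$ in both. So it equals
\[\Lambda^v:=\{x\in\Lambda:\ \langle v,x\rangle\equiv0\bmod q\}\]
for some $v\in\Lambda^*\setminus q\Lambda^*$. The lattice $\ZZ v+q\Lambda^*$ has covolume $q^2$, so it has a nonzero vector of length less than $2q^{2/3}$. This vector is not in $q\Lambda^*$, because $H(z)\leq L/8$. We may therefore take $v$ primitive with $|v|\ll L^{2/3}$. By \eqref{ball}, there are $O(L^2)$ such vectors.

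Choose $x_0\in\Lambda$ with $\langle v,x_0\rangle=1$, so that $\Lambda^v=(\Lambda\cap v^\perp)\oplus\ZZ qx_0$. Of the $q^2+q+1$ lattices containing $\Lambda^v$ with index $q$, all but $q+1$ have the form
\[(\Lambda\cap v^\perp)\oplus\ZZ(x_0-u'/q)=(1-u'v^\top/q)\Lambda,\qquad u'\in\Lambda\cap v^\perp\ \text{taken modulo }q.\]
We discard the exceptions, which account for $O(L^4)$ points of $\Nc$. The other points are $w=\Gamma z(1+u'v^\top/q)$ with $u'\not\equiv0\bmod q$.

\emph{Step 2: closed horocycles.} Consider those $v$ that are orthogonal to some primitive $b\in\Lambda$ with $|b|<L^{3/10}$. Each $b$ allows $O(1+L^{4/3}/|b|)$ primitive vectors $v$. By \eqref{ball}, there are $O(L^{2-1/30})$ such $v$ in all. We discard the corresponding $O(L^{5-1/30})$ points.

For every other $v$, fix a reduced basis $b_1,b_2$ of $\Lambda\cap v^\perp$. It satisfies $L^{3/10}\leq|b_1|\leq|b_2|\ll|v|/|b_1|\ll L^{11/30}$. By the pigeonhole principle, $u'\equiv au\bmod q$ for some $0<a<q$ and some $u=n_1b_1+n_2b_2\neq0$ with integers $|n_1|,|n_2|\leq(2L)^{1/2}$. Thus every remaining point has the form
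\[w=\Gamma z\Bigl(1+\frac aqZ\Bigr),\qquad Z=uv^\top,\qquad Z^2=0,\qquad1\ll\|Z\|=|u||v|\ll L^{23/15}.\]
Here $Z$ belongs to a set of $O(L^3)$ matrices which does not depend on $q$.

\emph{Step 3: progressions.} By Dirichlet's theorem,
\[\frac aq=\frac bc+\frac d{cq},\qquad0\leq b\leq c\leq L^{4/5},\quad\gcd(b,c)=1,\quad|d|\leq2L^{1/5},\]
and $d=ac-bq\neq0$ because $q\nmid ac$. Given $(b,c,d)$, the integer $q\in[L,2L]$ lies in a single residue class modulo $c$, and it determines $a$. So each quadruple $(Z,b,c,d)$ gives a progression of $O(L/c)$ points. The progressions with $c\leq Q$ have total length $O(L^3\cdot QL^{6/5})$. This is $O(L^5)$ for $Q=L^{4/5}$, and it allows us to discard the progressions with $c\leq L^{79/100}$.

For each of the others, put
\[w_0:=z\Bigl(1+\frac bcZ\Bigr),\qquad N:=\frac Lc,\qquad t:=\frac qc,\qquad\alpha:=\frac{d\|Z\|}{cL}.\]
Then $w=\Gamma w_0\bigl(1+(\alpha N/t)Z/\|Z\|\bigr)$, where $t\in[N,2N]$ lies in a fixed class modulo $1$. We have
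\[L^{1/5}\leq N\leq L^{21/100},\qquad L^{-2}\ll|\alpha|\ll L^{1/5+23/15-179/100}\leq L^{-1/20}.\]
If the progression contains a point that has not been removed, then $Y(w_0)\ll L^{1/6}$. By positivity we drop the condition that $q$ is prime. Lemma~\ref{horo} and the Cauchy--Schwarz inequality bound the sum of $|F|$ over the progression by $O(NL^{4-1/3200})$. The lengths $N$ add up to $O(L^5)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

\subsection{The mass in the cusp}
Let $\phi$ be arithmetically normalized, and write $\Gamma_\RR(s):=\pi^{-s/2}\Gamma(s/2)$. Rankin--Selberg unfolding \cite[Section~7.4]{Go} and Stade's formula \cite[Thm.~1.1]{St} give, for $\Re s>1$,
\[\int_X|\phi(w)|^2E(w,s)\,dw=c_\phi\,\frac{L(s,\phi\times\tilde\phi)}{\zeta(3s)\Gamma_\RR(3s)}\prod_{j,l=1}^3\Gamma_\RR(s+\mu_j-\mu_l),\]
where $c_\phi$ does not depend on $s$. The residue of $E(w,s)$ at $s=1$ is an absolute constant, and that of $L(s,\phi\times\tilde\phi)$ is $L(1,\phi,\Ad)=\|\phi\|_2^2$. So $c_\phi\prod_{j,l}\Gamma_\RR(1+\mu_j-\mu_l)$ is an absolute constant. By Stirling's formula and \eqref{RSbound}, the integral is $O_s(T^{3(s-1)+\eps})$ for fixed real $s>1$.

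Passing to the dual form, we get the same bound with $E(w^{-\top},s)$ in place of $E(w,s)$. Since $H(w)^s\ll E(w,s)+E(w^{-\top},s)$, the choices $s=1+\eps$ and $s=4/3$ yield
\begin{equation}\label{mass}
\int_X|\phi|^2H\ll T^\eps,\qquad\int_X|\phi|^2H^{4/3}\ll T^{1+\eps}.
\end{equation}

\subsection{Conclusion}
Let $\Kc:=(\ov\kappa)_z$, with $\kappa$ from Lemma~\ref{test}. By \eqref{eigen} and unfolding,
\begin{equation}\label{pretrace}
|\phi(z)|\leq|\langle\phi,\Kc\rangle|,\qquad\langle\Tc_{m,n}\Kc,\Kc\rangle=\sum_{\gamma\in\Mc(m,n)}\Psi(z^{-1}\gamma z).
\end{equation}
Write $H=H(z)$. The case $m=n=1$, together with \eqref{Psi} and Lemma~\ref{cusp}(c), shows that
\[\|\Kc\|_2^2\ll T^\eps\bigl(T^3+T^2H+T^{3/2}H^{4/3}\bigr).\]
On the support of $\Kc$ we have $H(w)\asymp H$. By \eqref{mass}, the integral of $|\phi|^2$ over this support is $\ll T^\eps\min(H^{-1},TH^{-4/3})$. The Cauchy--Schwarz inequality now gives
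\[|\phi(z)|^2\ll T^\eps\bigl(T^3H^{-1}+T^{5/2}\bigr),\]
which is Theorem~\ref{thm1}.

\section{Proof of Theorem~\ref{thm2}}

Let $\phi$ be $L^2$-normalized, and let $H(z)\leq\lambda_\phi^{3/20+3\delta}$. With the parameters \eqref{param} we have $H(z)\leq L/8$, as $T$ is large. We shall prove that
\begin{equation}\label{goal}
|\phi(z)|^2\ll T^{3+\eps}/L.
\end{equation}

\subsection{The amplifier}
Let $a_p$ and $b_p$ be the eigenvalues of $A_p$ and $B_p$ on $\phi$. By \eqref{hecke} we have $|a_p|^2-b_p\geq1$, so $|a_p|+|b_p|\geq1$. Choose complex numbers $x_p$ of modulus one and signs $x_p'$ with $x_pa_p=|a_p|$ and $x_p'b_p=|b_p|$. Put $A:=\sum_{p\in\Pc}x_pA_p$ and $B:=\sum_{p\in\Pc}x_p'B_p$. By \eqref{pretrace},
\[|\Pc|\,|\phi(z)|\leq|\langle(A+B)\phi,\Kc\rangle|\leq\|A^*\Kc\|_2+\|B\Kc\|_2.\]
The relations \eqref{hecke} and the spectral theorem give the operator inequality $B_p^2\leq2p^{-4}\Tc_{p^2,p^2}+O(1)$. We use it for the diagonal terms of $B^2$. Expanding both norms by \eqref{hecke} and \eqref{pretrace}, we obtain
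\begin{equation}\label{amp}
|\Pc|^2|\phi(z)|^2\ll L\sum_{\gamma\in\Gamma}|\Psi(z^{-1}\gamma z)|+L^{-2}\sum_{\gamma\in\Mc_1}|\Psi(z^{-1}\gamma z)|+L^{-4}\,\Sigma(\Psi),
\end{equation}
where
\[\Sigma(f):=\sum_{p,q\in\Pc}\Bigl|\sum_{\gamma\in\Mc(pq,pq)}f(z^{-1}\gamma z)\Bigr|.\]

\subsection{The contribution of the singular terms}
We decompose dyadically as in \eqref{dyadic}, and we use $T\geq L^{13/4}$ and $L^5=T^{3/2+5\theta}$. Lemmas~\ref{cusp}(c) and \ref{count} give, for $T^{-1}\leq\sigma_0\leq1$,
\begin{gather}
\sum_{\gamma\in\Gamma}\omega(z^{-1}\gamma z)\ll T^\eps,\qquad\sum_{\gamma\in\Mc_1}\omega(z^{-1}\gamma z)\ll T^\eps L^3,\label{first}\\
\sum_{\substack{\gamma\in\Mc_2\\r_0(z^{-1}\gamma z)\leq\sigma_0}}\omega(z^{-1}\gamma z)\ll T^\eps L^5\bigl(1+T^{5\theta}\sigma_0^{3/2}\bigr).\label{second}
\end{gather}
By \eqref{Psi} and \eqref{first}, the first two terms in \eqref{amp} are $O(T^{3+\eps}L)$. Since $|\Pc|\gg L/\log L$, the bound \eqref{goal} reduces to
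\begin{equation}\label{Sigma}
\Sigma(\Psi)\ll T^{3+\eps}L^5.
\end{equation}
If $U<T^{1-\eta}$, then $(U/T)^{1/2}<T^{-5\theta}$, and \eqref{Sigma} follows from \eqref{Psi} and \eqref{second} with $\sigma_0=1$. So assume $U\geq T^{1-\eta}$. Taking $\sigma_0=2T^{-\eta}$ in \eqref{second}, we see that $\Sigma((1-\chi)\Psi)\ll T^{3+\eps}L^5$. It remains to treat $\Sigma(\chi\Psi)$.

\subsection{The contribution of the regular terms}
Let $f$ be a wave. By Lemma~\ref{equi}, the terms with $p=q$ contribute $O(L^9)$ to $\Sigma(f)$. For $p\neq q$, every element of $\Mc(pq,pq)$ is uniquely a product $\gamma\gamma'$, with $\gamma\in\Mc(p,p)$ and $\gamma'$ in a fixed set of representatives of $\Gamma\bs\Mc(q,q)$. Therefore, by Lemma~\ref{neighbours},
\[\Sigma(f)\ll L^9+\sum_{p\in\Pc}\sum_{w\in\Nc}\Bigl|\sum_{\gamma\in\Mc(p,p)}f(z^{-1}\gamma w)\Bigr|\ll L^{10-1/3200}.\]
We insert this into Lemma~\ref{waves}, whose error term is negligible by Lemma~\ref{count}. The result is
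\[\Sigma(\chi\Psi)\ll T^{3/2+9\eta}L^{10-1/3200}=T^3L^5\cdot T^{95\theta}L^{-1/3200}.\]

\subsection{Conclusion}
We have $95\theta=7.6\cdot10^{-5}<\frac3{10}\cdot\frac1{3200}$, so the last factor is at most one. This proves \eqref{Sigma} and \eqref{goal}. In terms of the eigenvalue,
\begin{equation}\label{bulk}
\phi(z)\ll\lambda_\phi^{27/40-2\delta+\eps},
\end{equation}
and Theorem~\ref{thm2} follows.

\section{Proof of Theorem~\ref{thm3}}

Let $\phi$ be arithmetically normalized. Then $\|\phi\|_2\ll\lambda_\phi^\eps$ by \eqref{mass}, so \eqref{bulk} holds for $\phi$ whenever $H(z)\leq\lambda_\phi^{3/20+3\delta}$. At all other points, Theorem~\ref{thm1} gives
\[\phi(z)\ll\lambda_\phi^{3/4-3/40-3\delta/2+\eps}+\lambda_\phi^{5/8+\eps}.\]
Hence
\begin{equation}\label{final}
\|\phi\|_\infty\ll\lambda_\phi^{27/40-3\delta/2+\eps},
\end{equation}
which implies Theorem~\ref{thm3}.

\end{document}
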